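\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tn}{\mathbb{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\es}{\eta_{\mathrm{small}}^{\omega}}
\newcommand{\eb}{\eta_{\mathrm{big}}^{\omega}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
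\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Absolute continuity outside a zero-dimensional set]{Absolute continuity of non-homogeneous self-similar measures outside a zero-dimensional set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which self-similar measures on the line are absolutely continuous, up to a set of parameters of Hausdorff dimension zero. The exceptional set lies in the space of all contraction ratios and normalised translations, and does not depend on the weights. Outside it, absolute continuity holds if and only if the random walk entropy exceeds the Lyapunov exponent, or the two are equal and the weak separation property holds. This extends a theorem of K\"aenm\"aki and Orponen to all non-trivial analytic families, with variable contraction ratios and without transversality. We also prove that every planar self-similar measure of dimension greater than one has absolutely continuous projections outside a zero-dimensional set of directions. Arbitrary overlaps, rotations and reflections are allowed.
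\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
How often does a self-similar measure with enough entropy fail to be absolutely continuous? Our starting point is the work of K\"aenm\"aki and Orponen \cite{KO} on this problem, and we answer the two questions left open there.

\subsection{Statement of the main result}
The main theorem concerns all lists of $m$ similitudes at once. The result for one-parameter families is deduced afterwards. Logarithms are to base $2$, and $H$ denotes Shannon entropy.

\begin{definition}[Setting]\label{setting}
Let $m \geq 2$, and let
\[
\Psi = (\psi_1,\ldots,\psi_m) = (\lambda_1x + t_1,\ldots,\lambda_mx + t_m), \qquad 0 < |\lambda_j| < 1, \quad t_j \in \R.
\]
For a word $\bi = i_1\cdots i_n$, put $\psi_\bi = \psi_{i_1} \circ \cdots \circ \psi_{i_n}$ and $\lambda_\bi = \lambda_{i_1}\cdots\lambda_{i_n}$. A probability vector $\bp \in (0,1)^m$ determines the \emph{self-similar measure} $\mu$, the probability measure with $\mu = \sum_j p_j\psi_{j\sharp}\mu$. Let $i_1,i_2,\ldots$ be independent letters with law $\bp$, and let $g_n$ be the random map $\psi_{i_1\cdots i_n}$. The \emph{random walk entropy} and the \emph{Lyapunov exponent} are
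\[
h := \lim_{n \to \infty} \frac{H(g_n)}{n} = \inf_{n \geq 1} \frac{H(g_n)}{n} \quad\text{and}\quad \chi := -\sum_{j = 1}^m p_j\log|\lambda_j|.
\]
If all the $\psi_j$ have the same fixed point, then $\mu$ is a point mass and $h = 0$. Otherwise we relabel the maps so that $\psi_1$ and $\psi_2$ have different fixed points, and a unique affine change of variables gives $t_1 = 0$ and $t_2 = 1$. We identify such a normalised list with the point
\[
\Psi = (\lambda_1,\ldots,\lambda_m,t_3,\ldots,t_m) \in \calP := ((-1,1) \setminus \{0\})^m \times \R^{m - 2}.
\]
\end{definition}

If distinct words of the same length give distinct maps, then $h = H(\bp)$, and $h/\chi$ is the similarity dimension.

\begin{definition}[Separation properties]\label{separation}
The list $\Psi$ has the \emph{weak separation property} (see \cite{Ze}) if the identity is an isolated point of
\[
\calG := \{\psi_\bi^{-1} \circ \psi_\bj : \bi,\bj \text{ finite words}\}.
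\]
It has \emph{exponential separation} if there is $c > 0$ such that, for infinitely many $n$, we have $|\psi_\bi(0) - \psi_\bj(0)| \geq c^n$ for all distinct words $\bi,\bj$ of length $n$ with $\lambda_\bi = \lambda_\bj$.
\end{definition}

\begin{thm}\label{main}
There is a set $\calE \subset \calP$ with $\Hd \calE = 0$ such that the following holds for every $\Psi \in \calP \setminus \calE$ and every $\bp$. The measure $\mu$ is absolutely continuous if and only if
\[
h > \chi, \qquad\text{or}\qquad h = \chi \text{ and $\Psi$ has the weak separation property.}
\]
Moreover, when $h > \chi$:
\begin{itemize}
\item[(a)] The density of $\mu$ lies in a Sobolev space $W^{\gamma,q}(\R)$ for some $\gamma > 0$ and $q > 1$.
\item[(b)] If $\Psi$ has exponential separation and $1 < q < \infty$, then the density lies in $L^q$ if and only if $\sum_j p_j^q|\lambda_j|^{1 - q} < 1$.
\end{itemize}
\end{thm}

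We project $\calE$ to the first $m$ coordinates and take the union over relabellings. This gives an exceptional set that does not involve the translations.

\begin{cor}\label{corRatios}
For all $(\lambda_1,\ldots,\lambda_m)$ outside a set of Hausdorff dimension zero, the conclusions of Theorem \ref{main} hold for all translations and all weights.
\end{cor}

\begin{cor}\label{corFamilies}
Let $U \subset \R$ be an open interval, and let $\Psi_u = (\lambda_j(u)x + t_j(u))_{j = 1}^m$, where $\lambda_j,t_j$ are real-analytic on $U$ and $0 < |\lambda_j| < 1$. Assume that
\begin{itemize}
\item[(N)] there is no open subinterval of $U$ on which the lists $\Psi_u$ are all affinely conjugate.
\end{itemize}
Then there is $E \subset U$ with $\Hd E = 0$ such that the conclusions of Theorem \ref{main} hold for $(\Psi_u,\bp)$, for all $u \in U \setminus E$ and all $\bp$.
\end{cor}

\begin{proof}
The claim is trivial if the maps have a common fixed point for every $u$. Otherwise, after relabelling, the normalisation of $\Psi_u$ is defined off a discrete set, and its coordinates are quotients of analytic functions on $U$. By (N), one coordinate is non-constant. Off a countable set this coordinate is locally bilipschitz, so the preimage of $\calE$ has dimension zero.
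\end{proof}

\subsection{Comparison to previous work}
The main theorem of \cite{KO} gives absolute continuity for $u$ outside a zero-dimensional set under the following hypotheses. The ratios $\lambda_j \in (0,1)$ are constant, and $\bp$ is fixed with $H(\bp) > \chi$. The family is analytic and transversal of finite order, which is condition (A1) there. Finally, there are three infinite words $\bi$ such that none of the three functions $u \mapsto \psi_{u,\bi}(0)$ is a convex combination of the other two, which is condition (A2). The case of variable ratios is recorded in \cite{KO} as open.

Corollary \ref{corFamilies} settles that case, and it contains the theorem of \cite{KO}. Indeed, transversality gives $h = H(\bp)$ for all but countably many $u$. Also, (A2) implies (N), because affine maps preserve convex combinations and the three functions are analytic. In the corollary there is no transversality assumption, exact overlaps may persist throughout the family, and $E$ does not depend on $\bp$. If the family is transversal, then exponential separation holds off a zero-dimensional set \cite[Appendix A]{KO}, and part (b) identifies exactly the finite $q$ for which the density is in $L^q$.

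For homogeneous families satisfying a non-degeneracy condition, absolute continuity with $L^q$ densities is due to Shmerkin \cite{Sh1,Sh2} and Shmerkin and Solomyak \cite{SS}. For non-homogeneous systems with fixed distinct translations and fixed weights, Saglietti, Shmerkin and Solomyak \cite{SSS} proved absolute continuity for Lebesgue almost every ratio vector with $H(\bp) > \chi$. By Corollary \ref{corRatios}, the exceptions that are not caused by exact overlaps have dimension zero. Solomyak \cite{So} proved power Fourier decay outside a zero-dimensional set of ratio vectors. Kittle and Kogler \cite{KK2} showed that a self-similar density always lies in some $L^q$ with $q > 1$, so the content of (a) is the fractional derivative. The borderline case $H(\bp) = \chi$ was treated by Ngai and Wang \cite{NW}, and absolute continuity under weak separation by Lau, Ngai and Rao \cite{LNR}.

The exact overlaps conjecture was recently proved, in the form $\Hd\mu = \min\{1,h/\chi\}$, by OpenAI \cite{OA} and by Kittle and Kogler \cite{KK1}. Their key entropy inequality, and their idea of applying it to sums of independent copies of one block of digits, are what allows us to dispense with separation. We need a dimension theorem for random measures, and we prove it in Section \ref{secDim}.

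The overall scheme is that of \cite{Sh1,SSS,KO}. Using the disintegration of \cite{GSSY}, we write $\mu$ as an average of convolutions $\es \ast \eb$, where the first factor has Fourier decay and the second has full dimension. The main new point in Section \ref{secFourier} is that a single factor of $\widehat{\es}$ can be made to see all the coordinates of $\Psi$. The Erd\H{o}s--Kahane argument then runs in $\calP$ itself. The case $h = \chi$ needs a different idea: in Section \ref{secCritical} we differentiate the system with respect to a transcendental parameter, and prove a rigidity statement.

\subsection{Application to projections of planar self-similar measures}
For a unit vector $e$, write $\pi_e(x) = e \cdot x$.

\begin{thm}\label{planar}
Let $\Psi$ be any finite list of contractive similitudes of $\R^2$. There is $E \subset S^1$ with $\Hd E = 0$ and the following property. If $\mu$ is a self-similar measure for $\Psi$ with $\Hd\mu > 1$, and $e \in S^1 \setminus E$, then $\pi_{e\sharp}\mu \ll \calL^1$, with a density in $W^{\gamma,q}(\R)$ for some $\gamma > 0$ and $q > 1$.
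\end{thm}

Zero-dimensionality of the set of singular directions was known for homogeneous systems with strong separation \cite{SS}, and for homotheties with exponential separation \cite{KO}. K\"aenm\"aki and Orponen asked, for homotheties, whether $\Hd\mu > 1$ alone is enough \cite[Section 1.3]{KO}. Theorem \ref{planar} shows that it is, for all similitudes. Jin and Sahlsten \cite{JS} obtain absolute continuity in every direction, under Diophantine and energy hypotheses. In general there can be singular directions even when the rotations are dense \cite{Ra}.

\begin{remark}
Simon and V\'ag\'o \cite{SV} showed that the natural measure on the Sierpi\'nski carpet has singular projections for a dense $G_\delta$ set of directions. All but countably many of these projections have $h = \log 8 > \log 3 = \chi$. So in Theorems \ref{main} and \ref{planar} the exceptional sets cannot in general be countable, or even of packing dimension zero. A constant family equal to one of these projections shows that (N) cannot be dropped.
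\end{remark}

\begin{remark}
When $h = \chi$, the only possible exceptions are the algebraic points of $\calP$; see Proposition \ref{critical}. Such exceptions occur. The maps $\frac{x}{2},\frac{x + 1}{2},\frac{x}{3},\frac{x + 1}{3},\frac{x + 2}{3}$ with weights $\frac14,\frac14,\frac16,\frac16,\frac16$ generate Lebesgue measure on $[0,1]$. Here $h = \chi$, since at most $2^a3^b$ compositions have ratio $2^{-a}3^{-b}$, but weak separation fails.
\end{remark}

\begin{remark}
The set $\calE$ is not explicit. Also, we do not determine the range of $q$ in (b) without exponential separation. In that generality the proof gives a density in $L^q$ whenever the $L^{q_1}$-dimension of $\mu$ is $1$ for some $q_1 > q$, but we have no formula for this dimension.
\end{remark}

\section{A model of random measures}\label{secModel}
We treat the line and the plane together. Let $d \in \{1,2\}$, and let $\psi_j(x) = A_jx + t_j$ be contractive similitudes of $\R^d$ with attractor $K$. Define $\mu$, $g_n$, $h$ and $\chi$ as before, with $\|A_j\|$ in place of $|\lambda_j|$, and let $A_\bi$ be the linear part of $\psi_\bi$. The point $Z := \lim g_n(0)$ has law $\mu$.

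The Hausdorff dimension of a measure is the essential infimum of its lower local dimension. We write $r_\sharp\nu$ for the image of $\nu$ under $x \mapsto rx$, and $I(\cdot\,;\cdot)$ for mutual information. Implicit constants may depend on the system and on the block lengths $N_0,N$ introduced below.

\subsection{Disintegration}
The \emph{type} of a word $\bi$ consists of the number of occurrences of each letter, together with $A_\bi$. If $d = 1$, the letter counts determine $A_\bi$, and we identify the type with the letter counts. Thus on the line the types do not depend on $\Psi$.

Words of length $N$ have at most $2(2N + 1)^{2m}$ types. To see this for $d = 2$, write the orthogonal part of $A_j$ as a rotation $R_j$, possibly composed with one fixed reflection. The orthogonal part of $A_\bi$ is then $\prod_j R_j^{k_j}$ with $|k_j| \leq N$, possibly composed with that reflection.

Fix $N_0,N \geq 1$. Cut the random sequence $i_1i_2\cdots$ into words $\ba_1\bb_1\ba_2\bb_2\cdots$, where each $\ba_n$ has length $N_0$ and each $\bb_n$ has length $N$. Let $\omega_n$ be the pair of types of $\ba_n$ and $\bb_n$. Then $\omega = (\omega_1,\omega_2,\ldots)$ is an i.i.d.\ sequence in a finite alphabet. Write $T$ for the shift, and $\omega|_n = (\omega_1,\ldots,\omega_n)$. The linear map
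\[
\Lambda_n := A_{\ba_1\bb_1\cdots\ba_n\bb_n} = 2^{-S_n}\Theta_n, \qquad \Theta_n \in O(d),
\]
depends only on $\omega|_n$. The increments of $S_n$ are i.i.d., take finitely many positive values, and have mean $\bar\chi := (N_0 + N)\chi$. Fix $L \in \N$ such that $LS_1 \geq 1$ always holds. Then $S_{Lj} \geq j$ for $j \in \N$.

We have $Z = Y + X$, where
\[
Y := \sum_{n \geq 1}\Lambda_{n - 1}\psi_{\ba_n}(0) \quad\text{and}\quad X := \sum_{n \geq 1}\Lambda_{n - 1}A_{\ba_n}\psi_{\bb_n}(0).
\]
Let $Y_n,X_n$ be the partial sums, and let $R$ be a constant bounding all of them. Given $\omega$, the words $\ba_n,\bb_n$ are independent, each is uniformly distributed among the words of its type, and $A_{\ba_n}$ is known. So $X$ and $Y$ are conditionally independent. Writing $\es$ and $\eb$ for the conditional laws of $Y$ and $X$, we obtain
\begin{equation}\label{disint}
\mu = \int \es \ast \eb \dd\tn(\omega).
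\end{equation}

For a unit vector $e \in \R^d$, let $\eta_e^\omega$ and $\eta_{e,n}^\omega$ be the conditional laws of $e \cdot X$ and $e \cdot X_n$. The second depends only on $\omega|_n$. With $e_n := \Theta_n^{-1}e$, we have
\begin{equation}\label{selfsim}
\eta_e^\omega = \eta_{e,n}^\omega \ast (2^{-S_n})_\sharp\eta_{e_n}^{T^n\omega} \quad\text{and}\quad \eta_{e,n + k}^\omega = \eta_{e,n}^\omega \ast (2^{-S_n})_\sharp\eta_{e_n,k}^{T^n\omega}.
\end{equation}
Given $\omega$, a sum of $k$ copies of $X_n$ depends only on how many times each word is used in each of the $n$ positions. Therefore
\begin{equation}\label{fewAtoms}
(\eta_{e,n}^\omega)^{\ast k} \text{ has at most } (k + 1)^{m^Nn} \text{ atoms.}
\end{equation}

\subsection{Choosing the block length}
We first record a standard bound.

\begin{lemma}\label{upperBound}
We have $H(g_n) \geq I(g_n;Z) \geq n\chi\Hd\mu - o(n)$. In particular, $h \geq \chi\Hd\mu$.
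\end{lemma}

\begin{proof}
Let $Q$ be the cube containing $Z$ in a grid of mesh $2^{-n\chi}$. By Fatou's lemma, $H(Q) \geq n\chi\Hd\mu - o(n)$. Since $Z \in g_n(K)$, we also have
\[
H(Q \mid g_n) \lesssim 1 + \E\big|n\chi + \log\|A_{i_1\cdots i_n}\|\big| \lesssim \sqrt{n}.
\]
Finally, $I(g_n;Z) \geq H(Q) - H(Q \mid g_n)$.
\end{proof}

Call a unit vector $e$ \emph{generic} if $\pi_e$ is injective on the countable set of points $\psi_\bi(0)$. For $d = 1$ both unit vectors are generic, and for $d = 2$ all but countably many are.

\begin{lemma}\label{choiceN}
Fix $N_0$. The following statements hold for all sufficiently large $N$.
\begin{itemize}
\item[(a)] If $h > \chi$, then $\E H(\eta_{e,n}^\omega) \geq (\bar\chi + 1)n$ for all $n$ and all generic $e$.
\item[(b)] If $\Hd\mu > 1$, then $\Hd\eb > 1$ almost surely.
\end{itemize}
\end{lemma}

\begin{proof}
Put $c_N := H(\omega_1) + N_0\log m$. By the bound on the number of types, $c_N = O(\log N)$ as $N \to \infty$.

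The map $g_{n(N_0 + N)}$ is $x \mapsto \Lambda_nx + Y_n + X_n$. For generic $e$, it is determined by $\omega|_n$, the words $\ba_1,\ldots,\ba_n$, and $e \cdot X_n$. Hence $n(N_0 + N)h \leq nc_N + \E H(\eta_{e,n}^\omega)$, which gives (a).

For (b), fix a realisation of the letters, put $r = 2^{-S_n}$, and draw a second, independent sequence of letters. With probability at least $\tn(\omega|_n)m^{-N_0n}$, it has the same $\omega|_n$ and the same $\ba_1,\ldots,\ba_n$. Given this, its partial sum $X_n$ lies within $(R + 1)r$ of the original $X$ with probability at least $\eb(B(X,r))$. Its limit point then lies within $(4R + 1)r$ of $Z$. Thus
\[
\tn(\omega|_n)\,m^{-N_0n}\,\eb(B(X,r)) \leq \mu(B(Z,(4R + 1)r)).
\]
By the law of large numbers, the lower local dimension of $\eb$ at $X$ is almost surely at least $\Hd\mu - c_N/\bar\chi$. This exceeds $1$ for large $N$.
\end{proof}

\section{Fourier decay estimates}\label{secFourier}
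In this section a parameter $z$ ranges over a compact set $\calK$, in one of two settings.
\begin{itemize}
\item[(L)] $d = 1$ and $e = 1$. The parameter is $z = \Psi$, and $\calK \subset \calP$ is a closed cube. We take one value of $L$ valid throughout $\calK$.
\item[(P)] $d = 2$, and $\Psi$ is fixed with $\Hd K > 1$. The parameter is $z = e$, and $\calK = S^1$.
\end{itemize}
In both settings, $\omega$ is a function of the letters which does not involve $z$ or $\bp$.

\begin{proposition}\label{fourierProp}
There is $N_0$, equal to $2m$ in \textup{(L)} and depending only on $\Psi$ in \textup{(P)}, such that the following holds. For each $N$ there is a set $E(N,\calK) \subset \calK$ of Hausdorff dimension zero such that, for all $z \in \calK \setminus E(N,\calK)$ and all $\bp$, there is $\delta > 0$ with
\begin{equation}\label{decay}
\tn\Big\{\sup_{2^{j - 1} \leq |\xi| \leq 2^{j + 1}}|\widehat{\es}(\xi e)| > 2^{-\delta j}\Big\} \leq 2^{-\delta j} \qquad\text{for all large } j \in \N.
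\end{equation}
\end{proposition}

It is enough to consider $\xi > 0$. We use the maximum norm on $\R^D$.

\subsection{A type which sees the parameter}
We will choose a type $\tau_0$ of length $N_0$, and vectors $\Delta_1,\ldots,\Delta_D$ of the form $\psi_\ba(0) - \psi_{\ba'}(0)$, with $\ba$ and $\ba'$ of type $\tau_0$. Given $\omega$, $z$ and $\xi$, we then put
\[
v_i := (\xi e \cdot \Lambda_i\Delta_1,\ldots,\xi e \cdot \Lambda_i\Delta_D) \in \R^D, \qquad i \geq 0.
\]

\begin{lemma}\label{typeLemma}
These choices can be made independently of $N$, in such a way that the following holds with some $B = B(N,\calK) \geq 2$. Let $z,z' \in \calK$ and $\xi,\xi' \in [2^{j - 1},2^{j + 1}]$, and let $(v_i)$ and $(v_i')$ be the corresponding sequences, for the same $\omega$. Then
\begin{equation}\label{lip}
|v_{i - 1} - v_{i - 1}'| \leq B|v_i - v_i'|, \qquad |v_{Lj}| \leq B, \qquad |z - z'| \leq B2^{-j}|v_0 - v_0'|.
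\end{equation}
\end{lemma}

\begin{proof}
The middle inequality follows from $S_{Lj} \geq j$ in both settings.

In (L), let $\tau_0$ be the type in which each letter occurs twice. Since $t_1 = 0$ and $t_2 = 1$, for each letter $l$ we have
\[
\psi_{l1} - \psi_{1l} \equiv (1 - \lambda_1)t_l \quad\text{and}\quad \psi_{l21} - \psi_{l12} \equiv (1 - \lambda_1)\lambda_l.
\]
Each of these pairs of words can be completed to type $\tau_0$ by a common suffix, which does not change the difference. So we can take $D = 2m - 1$ and $(\Delta_1,\ldots,\Delta_D) = (1 - \lambda_1)(1,z)$. This gives
\[
v_i = s_i \cdot (1,z), \qquad s_i := (1 - \lambda_1)\Lambda_i\xi \in \R.
\]
The identity $s_i(z - z') = (s_iz - s_i'z') - (s_i - s_i')z'$ shows that
\begin{equation}\label{seesParameter}
|v_i|\,|z - z'| \lesssim |v_i - v_i'|.
\end{equation}
As $|v_0| \gtrsim 2^j$, the last inequality in \eqref{lip} follows. Next, $v_{i - 1} = \theta(z)v_i$, where $\theta = 1/\lambda_{\ba_i\bb_i}$ is one of finitely many smooth functions on $\calK$, determined by $\omega_i$. By \eqref{seesParameter},
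\[
|v_{i - 1} - v_{i - 1}'| \leq |\theta(z) - \theta(z')|\,|v_i| + |\theta(z')|\,|v_i - v_i'| \lesssim |v_i - v_i'|.
\]

In (P), the differences $\psi_\ba(0) - \psi_{\ba'}(0)$, over all pairs of words of equal type, span $\R^2$. Indeed, if they were all orthogonal to a unit vector $e$, then $\pi_e(K)$ could be covered by polynomially many intervals of exponentially small length. It would have box dimension zero, and this would force $\Hd K \leq 1$.

Choose such a pair $\ba,\ba'$ with difference $\Delta_1 \neq 0$. Choose another pair $\bc,\bc'$ such that $\Delta_2 := A_\ba(\psi_\bc(0) - \psi_{\bc'}(0))$ is linearly independent of $\Delta_1$. The words $\ba\bc$, $\ba'\bc$ and $\ba\bc'$ have a common type $\tau_0$, and produce the differences $\Delta_1$ and $\Delta_2$. Now $v_i$ is the image of $\Lambda_i^{\top}(\xi e)$ under a fixed invertible linear map. The two remaining inequalities follow from $\Lambda_i^\top = A_{\ba_i\bb_i}^\top\Lambda_{i - 1}^\top$ and $\xi|e - e'| \lesssim |\xi e - \xi'e'|$.
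\end{proof}

Call $i \geq 0$ \emph{marked} if $\ba_{i + 1}$ has type $\tau_0$. In the product
\begin{equation}\label{product}
\widehat{\es}(\xi e) = \prod_{i \geq 0}\E\big[\exp\big({-2\pi}\sqrt{-1}\,\xi e \cdot \Lambda_i\psi_{\ba_{i + 1}}(0)\big) \bigm| \omega\big],
\end{equation}
each factor is an average of at most $m^{N_0}$ complex numbers of modulus one. If $i$ is marked and $\dist(v_i,\Z^D) > \rho$, then two of these numbers have a sum of modulus at most $2\cos\pi\rho$. The modulus of the factor is then at most $1 - c\rho^2$, where $c = c(m,N_0) > 0$.

\subsection{The counting argument}
The next lemma follows the method of Erd\H{o}s \cite{Er} and Kahane \cite{Ka}. Fix an integer $\ell \geq 2$ and put $\rho := B^{-2\ell}/10$. For large $j$, let $M := \lfloor Lj/\ell\rfloor$, and split $\{0,\ldots,M\ell - 1\}$ into $M$ consecutive \emph{windows} of length $\ell$. A window is \emph{resonant} if it contains an index $i$ with $\dist(v_i,\Z^D) \leq \rho$.

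Let $\mathrm{Bad}_j(\omega)$ be the set of $z \in \calK$ for which some $\xi \in [2^{j - 1},2^{j + 1}]$ makes all but at most $2M/\ell$ windows resonant. This set depends on $\omega$ only through $\omega|_{Lj}$.

\begin{lemma}\label{counting}
For every $\omega$, the set $\mathrm{Bad}_j(\omega)$ meets at most $C_\ell2^{\epsilon_\ell j}$ dyadic cubes of side $2^{-j}$. Here $C_\ell$ and $\epsilon_\ell$ do not depend on $\omega$, $j$ or $\bp$, and $\epsilon_\ell \to 0$ as $\ell \to \infty$.
\end{lemma}

\begin{proof}
Let $(z,\xi)$ be as in the definition of $\mathrm{Bad}_j(\omega)$. In the $a$th window choose an index $i(a)$, with $\dist(v_{i(a)},\Z^D) \leq \rho$ if the window is resonant. Let $\bn_a \in \Z^D$ be a point nearest to $v_{i(a)}$. The indices $i(a)$ and the set of resonant windows can be specified in at most $(2\ell)^M$ ways. We fix these data, and compare two pairs $(z,\xi)$ and $(z',\xi')$ which produce them.

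Since $Lj - i(M) \leq 2\ell$, the first two inequalities in \eqref{lip} leave $O_\ell(1)$ possibilities for $\bn_M$. Suppose that $\bn_{a + 1} = \bn_{a + 1}'$. Since $i(a + 1) - i(a) \leq 2\ell$, we get $|\bn_a - \bn_a'| \leq B^{2\ell} + 1$. If the windows $a$ and $a + 1$ are both resonant, we get the better bound
\[
|\bn_a - \bn_a'| \leq 2\rho B^{2\ell} + 2\rho < 1.
\]
So $\bn_{a + 1}$ determines $\bn_a$, except for at most $4M/\ell$ values of $a$, where it leaves at most $(B^{2\ell} + 2)^D$ possibilities. The total number of possibilities for the data and $\bn_1$ is therefore
\[
\lesssim_\ell (2\ell)^M(B^{2\ell} + 2)^{4DM/\ell} \leq 2^{\epsilon_\ell j}, \qquad \epsilon_\ell = O(\ell^{-1}\log\ell).
\]
By \eqref{lip}, each possibility confines $z$ to a set of diameter at most $B^{\ell + 1}2^{-j}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fourierProp}]
The set $\mathrm{Bad}_j(\omega)$ is determined by the word $\bi$ formed by the first $n := Lj(N_0 + N)$ letters. Give $\bi$ the weight $\bar p(\bi)$ equal to the reciprocal of the number of words with the same letter counts. For every $\bp$, the probability of $\bi$ is at most $\bar p(\bi)$. Also $\sum_\bi\bar p(\bi) \leq (n + 1)^m$.

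Call a dyadic cube of side $2^{-j}$ \emph{heavy} if the words for which it meets $\mathrm{Bad}_j(\omega)$ have total weight greater than $2^{-j/\ell}$. By Lemma \ref{counting}, there are at most $C_\ell(n + 1)^m2^{(\epsilon_\ell + 1/\ell)j}$ heavy cubes. So the set $E_\ell$ of points of $\calK$ lying in a heavy cube for infinitely many $j$ has dimension at most $\epsilon_\ell + 1/\ell$. Consequently
\[
E(N,\calK) := \bigcup_{\ell_0}\bigcap_{\ell \geq \ell_0}E_\ell
\]
has dimension zero.

Fix $z \notin E(N,\calK)$ and $\bp$. There are arbitrarily large $\ell$ with $z \notin E_\ell$. Choose one so large that a window contains no marked index with probability at most $1/(2\ell)$. By Hoeffding's inequality, outside an event of probability $\exp(-M/(2\ell^2))$, at most $M/\ell$ windows contain no marked index. For large $j$ we also have $\tn\{z \in \mathrm{Bad}_j(\omega)\} \leq 2^{-j/\ell}$.

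Outside these two events, for every $\xi \in [2^{j - 1},2^{j + 1}]$, at least $M/\ell$ non-resonant windows contain a marked index. Then \eqref{product} gives $|\widehat{\es}(\xi e)| \leq (1 - c\rho^2)^{M/\ell}$. Since $M \geq Lj/\ell - 1$, this proves \eqref{decay}.
\end{proof}

\section{Dimension of $\eb$}\label{secDim}
Let $G \subset O(d)$ be the group generated by the possible values of $\Theta_1$. We consider a $G$-invariant set $V$ of unit vectors, in one of two cases.
\begin{itemize}
\item[(I)] $G$ is finite, $V$ is a single orbit consisting of generic vectors, and $h > \chi$.
\item[(II)] $d = 2$, $G$ is infinite, $V = S^1$, and $\Hd\mu > 1$.
\end{itemize}
In both cases we assume that $N$ is large enough for Lemma \ref{choiceN}. Let $u_t$ be the uniform probability density on $[0,2^{-t}]$.

\begin{proposition}\label{dimProp}
In cases \textup{(I)} and \textup{(II)}, for every $\epsilon > 0$ there are $q \in (1,2)$ and $C < \infty$ such that
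\[
\E\|\eta_{e,n}^\omega \ast u_{S_n}\|_q^q \leq C2^{\epsilon(q - 1)n}, \qquad e \in V, \; n \geq 1.
\]
\end{proposition}

We first prove the corresponding statement for entropy.

\subsection{Entropy at a given scale}
Let $\nu$ be a compactly supported probability measure on $\R$. Let $H_t(\nu)$ be its entropy with respect to a grid of mesh $2^{-t}$, averaged over the translates of the grid. Equivalently,
\[
H_t(\nu) = t - \int f\log f, \qquad f = \nu \ast u_t.
\]
We use the following standard facts; see \cite[Section 2]{Va}.
\begin{itemize}
\item[(H1)] $H_t$ is concave and translation invariant, and $H_t((2^{-s})_\sharp\nu) = H_{t - s}(\nu)$. It differs by $O(1)$ from the entropy for any one grid of mesh $2^{-t}$, and $|H_t - H_s| \leq |t - s| + O(1)$.
\item[(H2)] For $w \in \N$, the difference $H_t - H_{t - w}$ is an average of conditional entropies for nested grids. So it takes values in $[0,w]$, and is concave and translation invariant. In particular, neither $H_t$ nor $H_t - H_{t - w}$ decreases under convolution.
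\item[(H3)] $H_t(\nu \ast \nu' \ast \sigma) - H_t(\nu \ast \nu') \leq H_t(\nu \ast \sigma) - H_t(\nu)$.
\end{itemize}
Property (H3) is the data processing inequality: the right side is the information about a sample of $\sigma$ that remains after adding independent noise with density $\nu \ast u_t$.

For finitely supported $\nu$ and $j \in \Z$, let $P_j(\nu)$ be the largest value of $\sum_ia_i$ such that
\[
\nu \geq \sum_ia_i\,\frac{\delta_{x_i} + \delta_{y_i}}{2}, \qquad a_i \geq 0, \quad 2^{-j - 2} \leq |x_i - y_i| \leq 2^{-j + 1}.
\]
Put $\calW(\nu) := \sum_jP_j(\nu)$, which is a finite sum.

\begin{lemma}\label{pairLemma}
For every $k \in \N$ there is $C_k < \infty$ such that $kH(\nu) \leq H(\nu^{\ast k}) + C_k\calW(\nu)$ for all finitely supported probability measures $\nu$ on $\R$.
\end{lemma}

This is a form of the key inequality of \cite[Lemma 3.2]{OA} and \cite[Theorem 1.3]{KK1}, and we claim no novelty for it. A proof of this form is given in Appendix \ref{appendix}. The next lemma uses repeated convolution, in the manner of \cite{KV,Ho,Va}.

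\begin{lemma}\label{gain}
There is an absolute constant $C_0 > 0$ with the following property. Let $w \in \N$, $v = 2w + 2$ and $j \in \Z$. If $(H_j - H_{j - w})(\eta) \leq w - C_0$, then for every finitely supported $\nu$,
\[
(H_j - H_{j - v})(\nu \ast \eta) \geq (H_j - H_{j - v})(\eta) + \tfrac12\,4^{-w}P_j(\nu).
\]
\end{lemma}

\begin{proof}
By scaling and (H2), we may assume that $j = 0$ and $\nu = \frac12(\delta_0 + \delta_a)$, with $\frac14 \leq a \leq 2$. Let $k = 4^w$. The binomial law $\nu^{\ast k}$ gives mass $O(2^{-w})$ to each unit interval, and has standard deviation at most $2^w$. Hence $(H_0 - H_{-w})(\nu^{\ast k}) \geq w - O(1)$. By (H2) and the hypothesis,
\[
H_0(\eta \ast \nu^{\ast k}) \geq H_{-w}(\eta) + w - O(1) \geq H_0(\eta) + 1,
\]
if $C_0$ is large enough. By (H3), the first of the $k$ convolutions gives the largest increment, so $H_0(\eta \ast \nu) - H_0(\eta) \geq 4^{-w}$. Again by (H3),
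\[
H_{-v}(\eta \ast \nu) - H_{-v}(\eta) \leq H_{-v}(\nu) = a2^{-v} \leq \tfrac12\,4^{-w}.
\]
Subtracting gives the claim.
\end{proof}

\subsection{Full entropy dimension}
Put
\[
F_e(t) := \E H_t(\eta_e^\omega) \quad\text{and}\quad F(t) := \inf_{e \in V}F_e(t).
\]
Then $0 \leq F_e(t) \leq t + O(1)$ for $t \geq 0$. Since $|X - X_n| \leq R2^{-S_n}$ and $\E|S_n - \bar\chi n| \lesssim \sqrt n$, property (H1) gives, uniformly in $e$,
\begin{equation}\label{finiteLevel}
\E H_{S_n}(\eta_{e,n}^\omega) = F_e(\bar\chi n) + O(\sqrt n).
\end{equation}
If $\kappa$ is an almost surely finite stopping time for $\omega$, then $T^\kappa\omega$ is independent of $\omega|_\kappa$ and has the same law as $\omega$. So \eqref{selfsim} and (H2) give, for $w \in \N$,
\begin{equation}\label{stopping}
F_e(t + w) - F_e(t) \geq \E\big[F_{e_\kappa}(t - S_\kappa + w) - F_{e_\kappa}(t - S_\kappa)\big].
\end{equation}

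\begin{lemma}\label{fullEntropy}
In cases \textup{(I)} and \textup{(II)}, $F(t)/t \to 1$ as $t \to \infty$.
\end{lemma}

\begin{proof}[Proof in case \textup{(I)}]
Suppose that $\alpha := \liminf_{t \to \infty}F(t)/t < 1$.

\emph{Step 1: no range of scales has full entropy.} Let $e,e' \in V$ and $t \geq s$. Let $\kappa$ be the first $n$ with $S_n \geq t - s$ and $e_n = e'$. Since $G$ is finite and acts transitively on $V$, the sequence $(e_n)$ is an irreducible Markov chain on a finite set. Hence $\E|S_\kappa - (t - s)| = O(1)$. By \eqref{stopping} and (H1),
\[
F_e(t + w) - F_e(t) \geq F_{e'}(s + w) - F_{e'}(s) - C_1,
\]
with $C_1$ independent of $e,e',s,t,w$. Summing over $t = s,s + w,s + 2w,\ldots$ yields
\[
F_{e'}(s + w) - F_{e'}(s) \leq \alpha w + C_1, \qquad e' \in V, \; s \in \R.
\]
Fix $w$ with $(1 - \alpha)w \geq C_0 + C_1 + 1$. By Markov's inequality,
\begin{equation}\label{nonUniform}
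\tn\{(H_{s + w} - H_s)(\eta_{e'}^\omega) \leq w - C_0\} \geq 1/w, \qquad e' \in V, \; s \in \R.
\end{equation}

\emph{Step 2: convolution gains entropy in proportion to $\calW$.} Fix a finitely supported $\nu$, a vector $e' \in V$, and $s \in \R$. Let $\zeta^\omega := (2^{-s})_\sharp\eta_{e'}^\omega$, and
\[
J(j) := \E\big[H_j(\nu \ast \zeta^\omega) - H_j(\zeta^\omega)\big], \qquad j \in \Z.
\]
By (H2), the expression inside the expectation is non-negative and non-decreasing in $j$. Lemma \ref{gain} and \eqref{nonUniform} therefore give $J(j) - J(j - v) \geq 4^{-w}P_j(\nu)/(2w)$. The sum of the left sides over $j \leq t$ is at most $vJ(t)$. So, for all integers $t$ that are large enough in terms of $\nu$,
\begin{equation}\label{totalGain}
\E H_t(\nu \ast \zeta^\omega) \geq F(t - s) + c_1\calW(\nu), \qquad c_1 := 4^{-w}/(2wv).
\end{equation}

\emph{Step 3: the contradiction.} Fix $n$ and $e \in V$. Decompose $\eta_{e,n}^\omega = \sum_Qa_Q\nu_Q$ into its normalised restrictions to the intervals $Q$ of the standard grid of mesh $2^{-S_n}$. This decomposition depends only on $\omega|_n$. By \eqref{finiteLevel}, the vector $a = (a_Q)$ satisfies
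\begin{equation}\label{coarse}
\alpha\bar\chi n - o(n) \leq \E H(a) \leq \bar\chi n + o(n).
\end{equation}
Lemma \ref{choiceN}(a) then gives $\E\sum_Qa_QH(\nu_Q) \geq n - o(n)$. Fix $k$, independent of $n$, with $m^N\log(k + 1) \leq k/2$. By \eqref{fewAtoms}, $H(\nu_Q^{\ast k}) \leq kn/2$. So Lemma \ref{pairLemma} gives
\begin{equation}\label{manyPairs}
\E\sum_Qa_Q\calW(\nu_Q) \geq \frac{k}{C_k}\Big(\frac n2 - o(n)\Big).
\end{equation}

By \eqref{selfsim}, $\eta_e^\omega = \sum_Qa_Q\,\nu_Q \ast \zeta$, where $\zeta = (2^{-S_n})_\sharp\eta_{e_n}^{T^n\omega}$. For $t \geq S_n$, an interval of length $2^{-t}$ meets the supports of only $O(1)$ of the measures $\nu_Q \ast \zeta$. Hence
\[
H_t(\eta_e^\omega) \geq H(a) + \sum_Qa_QH_t(\nu_Q \ast \zeta) - O(1).
\]
Condition on $\omega|_n$, and apply \eqref{totalGain} to each $\nu_Q$. For fixed $n$ only finitely many measures $\nu_Q$ occur, so this is allowed for all integers $t \geq t_0(n)$. Together with \eqref{coarse} and \eqref{manyPairs}, we obtain
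\[
F(t) \geq \E F(t - S_n) + \alpha\bar\chi n + c_2n - o(n), \qquad t \geq t_0(n),
\]
where $c_2 > 0$ does not depend on $n$, and the error term does not depend on $t$. By (H1), the same holds for real $t$.

Now fix $n$ large. There is $\alpha' > \alpha$ such that $\phi(t) := F(t) - \alpha't$ satisfies $\phi(t) \geq \E\phi(t - S_n)$ for all large $t$. Since $\phi$ is locally bounded and $S_n$ takes finitely many positive values, induction shows that $\phi$ is bounded below on $[0,\infty)$. This gives $\alpha \geq \alpha'$, a contradiction.
\end{proof}

\begin{proof}[Proof in case \textup{(II)}]
Here we use the local entropy averages of Hochman and Shmerkin \cite{HS}. Marstrand's theorem says that a planar measure of Hausdorff dimension greater than one has absolutely continuous projections in almost every direction; apply \cite[Theorem 9.7]{Ma} to restrictions of finite $1$-energy. By Lemma \ref{choiceN}(b), it follows that $H_w(\eta_e^\omega)/w \to 1$ for almost all $(\omega,e)$. So the non-negative continuous functions
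\[
D_w(e) := w - (F_e(w) - F_e(0)), \qquad w \in \N,
\]
satisfy $\int_{S^1}D_w = o(w)$, by dominated convergence. The integral is with respect to normalised length.

Let $\kappa(t)$ be the first $n$ with $S_n \geq t$. By \eqref{stopping} and (H1),
\[
w - (F_e(t + w) - F_e(t)) \leq \E D_w(e_{\kappa(t)}) + O(1), \qquad t \geq 0.
\]
Sum this over $t = 0,\ldots,M - 1$. Each $n$ equals $\kappa(t)$ for $O(1)$ integers $t$, and $\kappa(t) \lesssim M$. Therefore
\[
wM - wF_e(M) - w^2 \leq C\sum_{n \leq CM}\E D_w(e_n) + CM,
\]
with $C$ independent of $w$, $M$ and $e$.

The Ces\`aro means of the laws of a random walk on a compact group converge to the Haar measure of the closed subgroup generated by its steps \cite{KI}. The closure of $G$ contains $SO(2)$. Hence the Ces\`aro means of $\E D_w(e_n)$ tend to $\int D_w$, and the convergence is uniform in $e$ by equicontinuity. We conclude that
\[
\limsup_{M \to \infty}\Big(1 - \frac{F(M)}{M}\Big) \leq \frac{C^2}{w}\int_{S^1}D_w + \frac Cw.
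\]
Let $w \to \infty$.
\end{proof}

\subsection{From entropy to $L^q$ norms}
The last step adapts the argument used in \cite{SS} to prove continuity of $L^q$-dimensions at $q = 1$.

\begin{proof}[Proof of Proposition \ref{dimProp}]
Let $\nu,\nu'$ be probability measures, with $\nu'$ supported in $[-R,R]$. Let $t \geq 0$ and $R_1 := 2R + 3$. We claim that
\begin{equation}\label{submult}
\|\nu \ast (2^{-s})_\sharp\nu' \ast u_{s + t}\|_q^q \leq R_1^{q - 1}\|\nu \ast u_s\|_q^q\,\|\nu' \ast u_t\|_q^q.
\end{equation}
By scaling, assume $s = 0$. Let $Q$ run over a grid of unit intervals. The functions $\nu|_Q \ast \nu' \ast u_t$ have supports with overlap at most $R_1$, and $L^q$ norms at most $\nu(Q)\|\nu' \ast u_t\|_q$. So the left side is at most $R_1^{q - 1}\sum_Q\nu(Q)^q\|\nu' \ast u_t\|_q^q$. Averaging over translates of the grid turns $\sum_Q\nu(Q)^q$ into $\|\nu \ast u_0\|_q^q$, which proves the claim.

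Put $M_n(q) := R_1^{q - 1}\sup_{e \in V}\E\|\eta_{e,n}^\omega \ast u_{S_n}\|_q^q$. By \eqref{selfsim}, \eqref{submult} and independence, $M_{n + k}(q) \leq M_n(q)M_k(q)$. For fixed $k$, the densities $f = \eta_{e,k}^\omega \ast u_{S_k}$ are uniformly bounded and have uniformly bounded supports. Hence
\[
\int f^q = 1 + (q - 1)\ln 2\int f\log f + O_k((q - 1)^2), \qquad 1 < q < 2.
\]
By \eqref{finiteLevel} and Lemma \ref{fullEntropy}, $\E\int f\log f = \bar\chi k - F_e(\bar\chi k) + O(\sqrt k) = o(k)$, uniformly in $e \in V$. Taking first $k$ large and then $q$ close to $1$, we get $M_k(q) \leq 2^{\epsilon(q - 1)k}$. Submultiplicativity completes the proof.
\end{proof}

\section{The critical case}\label{secCritical}
In this section $d = 1$, and the random model is not used.

\begin{proposition}\label{critical}
Let $\Psi \in \calP$, and suppose that $h = \chi$.
\begin{itemize}
\item[(a)] If $\Psi$ has the weak separation property, then $\mu \ll \calL^1$.
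\item[(b)] If $\mu \ll \calL^1$ and some coordinate of $\Psi$ is transcendental, then $\Psi$ has the weak separation property.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of \textup{(a)}]
Let $t \geq 1$, and let $\kappa$ be the first $n$ with $|\lambda_{i_1\cdots i_n}| \leq 2^{-t}$. Consider the possible values $\psi$ of $g_\kappa$ for which $\psi(K)$ meets a given interval of length $2^{-t}$, and fix one of them, $\psi_*$. The maps $\psi_*^{-1}\psi$ lie in a fixed compact subset of the affine group. They are uniformly separated, because $(\psi_*^{-1}\psi)^{-1}(\psi_*^{-1}\psi') \in \calG$. So there are $O(1)$ of them, and
\[
H(g_\kappa) \leq H_t(\mu) + O(1).
\]

Next, $H(g_\kappa) \geq h\,\E\kappa$. To see this standard fact, apply the stopping rule $k$ times in succession, and let $\kappa_k$ be the total number of letters used. With $n = \lfloor k\E\kappa\rfloor$, we have $\E|\kappa_k - n| = O_t(\sqrt k)$. The map $g_n$ is determined by the $k$ stopped maps, the number $\kappa_k$, and the letters between positions $n$ and $\kappa_k$. So $nh \leq kH(g_\kappa) + O_t(\sqrt k)$, and we let $k \to \infty$.

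By Wald's identity, $\chi\E\kappa \geq t$. Altogether $H_t(\mu) \geq t - O(1)$, which means that the densities $f_t = \mu \ast u_t$ satisfy $\int f_t\log f_t \leq O(1)$. As in Garsia's argument \cite{Ga}, they are uniformly integrable, so their weak limit $\mu$ is absolutely continuous.
\end{proof}

For (b), we need to know what the failure of weak separation produces. The next lemma is close to a construction of Fraser, Henderson, Olson and Robinson \cite{FHOR}. Write $\sigma_s(x) = x + s$.

\begin{lemma}\label{translations}
If $\Psi \in \calP$ does not have the weak separation property, then the closure $\overline\calG$ contains $\sigma_s$ for all $s \in \R$.
\end{lemma}

\begin{proof}
The sets $\calG$ and $\overline\calG$ are closed under inversion, and under the operations $g \mapsto \psi_\bi^{-1}g\psi_\bj$. Take $\gamma_k \in \calG \setminus \{\mathrm{id}\}$ tending to the identity. After passing to a subsequence, $\gamma_k(x) = x + \epsilon_k\ell_k(x)$, where $0 < \epsilon_k \to 0$ and the affine functions $\ell_k$ converge to some $\ell \not\equiv 0$. One of the maps $\psi_1^2,\psi_2^2$ has a fixed point $x_0$ with $\ell(x_0) \neq 0$. Call this map $\psi$, and let $r \in (0,1)$ be its ratio. Then
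\[
\psi^{-n}\gamma_k\psi^n(x) = x + r^{-n}\epsilon_k\,\ell_k(\psi^n(x)).
\]
Choose $n_k \to \infty$ with $r^{-n_k}\epsilon_k \in (r,1]$. Along a subsequence, these maps converge to $\sigma_b$ for some $b \neq 0$. Replacing $n_k$ by $n_k - p$ and taking inverses, we find that $\sigma_{\pm r^pb} \in \overline\calG$ for all $p \in \Z$.

If $g = \psi_\bi^{-1}\psi_\bj$, then $\psi_\bi^{-1}\sigma_s\psi_\bj = \sigma_{s/\lambda_\bi}\,g$. So for all $g \in \calG$ and $\epsilon > 0$, there is $s \in [r\epsilon,\epsilon]$ such that $\sigma_sg$ and $\sigma_{-s}g$ lie in $\overline\calG$. By compactness of $[r\epsilon,\epsilon]$, the same is true for all $g \in \overline\calG$. Iterating from the identity, we see that the closed set $\{s : \sigma_s \in \overline\calG\}$ is $\epsilon$-dense in $\R$ for every $\epsilon > 0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{critical}\textup{(b)}]
Let $\mathbb F \subset \R$ be the field generated by the coordinates of $\Psi$. It is not algebraic over $\mathbb Q$, so it has a non-zero derivation $\partial \colon \mathbb F \to \mathbb F$. Assuming that weak separation fails, we will show that $\partial = 0$.

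\emph{Step 1: an invariant graph.} For an invertible map $g(x) = ax + b$ with $a,b \in \mathbb F$, define
\[
\tilde g(x,y) := (ax + b,\; ay + (\partial a)x + \partial b), \qquad (x,y) \in \R^2.
\]
By the Leibniz rule, $g \mapsto \tilde g$ is a group homomorphism. The maps $\tilde\psi_j$ are contractions for the norm $|x| + \epsilon|y|$, if $\epsilon > 0$ is small. So $\tilde g_n(0,0)$ converges to a bounded random point $(Z,Z')$.

We now use the entropy argument from the theory of Poisson boundaries \cite{KV}. Let $\Xi$ be either $Z$ or $(Z,Z')$. Then $\Xi$ is the image, under an invertible map determined by $g_n$, of a copy of $\Xi$ built from $i_{n + 1},i_{n + 2},\ldots$. The chain rule therefore gives
\[
I(g_n;\Xi) = I(i_1\cdots i_n;\Xi) = nI(i_1;\Xi).
\]
Since $\Hd\mu = 1$, Lemma \ref{upperBound} yields
\[
\chi \leq I(i_1;Z) \leq I(i_1;(Z,Z')) \leq h = \chi.
\]
Hence $I(i_1\cdots i_n;Z' \mid Z) = 0$ for all $n$. So, given $Z$, the variable $Z'$ is independent of the whole sequence of letters, which determines it. It follows that $Z' = \Phi(Z)$ almost surely, for some bounded Borel function $\Phi$.

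Let $K_+ \subset K$ be the set where the density of $\mu$ is positive, and let $\Gamma$ be the graph of $\Phi$ over $K_+$. From now on we ignore points whose first coordinates form a Lebesgue null set. The law $\tilde\mu$ of $(Z,Z')$ is carried by $\Gamma$, and $\tilde\psi_{\bi\sharp}\tilde\mu \ll \tilde\mu$. Consequently
\begin{equation}\label{graph}
\tilde\psi_\bi(\Gamma) \subset \Gamma \qquad\text{for all words } \bi.
\end{equation}

\emph{Step 2: third differences vanish.} Let $g = \psi_\bi^{-1}\psi_\bj$, with ratio $a$. For almost every $x \in K_+ \cap g^{-1}(K_+)$, the points $\tilde\psi_\bj(x,\Phi(x))$ and $\tilde\psi_\bi(gx,\Phi(gx))$ lie on $\Gamma$ and have the same first coordinate. So they are equal, and $\tilde g(x,\Phi(x)) = (gx,\Phi(gx))$. Thus $\Phi \circ g - a\Phi$ agrees almost everywhere on $K_+ \cap g^{-1}(K_+)$ with an affine function.

Fix $s \in \R$. By Lemma \ref{translations}, we can let $g \to \sigma_s$ along a sequence in $\calG$. Then $\Phi \circ g \to \Phi \circ \sigma_s$ and $\mathbf 1_{K_+} \circ g \to \mathbf 1_{K_+} \circ \sigma_s$ locally in $L^1$, and almost everywhere along a subsequence. So on $K_+ \cap (K_+ - s)$, the function $\Phi(x + s) - \Phi(x)$ is an almost everywhere limit of affine functions, and is itself almost everywhere affine. In particular,
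\begin{equation}\label{third}
\Phi(x + 3s) - 3\Phi(x + 2s) + 3\Phi(x + s) - \Phi(x) = 0
\end{equation}
for every $s$, and almost every $x$ such that the four points lie in $K_+$. This property of the graph $\Gamma$ passes to every graph $\tilde g(\Gamma)$, since $\tilde g$ only rescales, translates, and adds an affine function.

\emph{Step 3: blowing up.} Define words $\bi_0 = \emptyset$ and $\bi_k = \bj_k\bi_{k - 1}$, where $\bj_k$ is an initial segment of a coding of a Lebesgue density point of $K_+$. If $\bj_k$ is long enough, then $\psi_{\bi_k}^{-1}(K_+)$ covers $[-k,k]$ up to measure $1/k$. By \eqref{graph}, the graphs $\tilde\psi_{\bi_k}^{-1}(\Gamma)$ increase with $k$. Their union is the graph of a measurable extension of $\Phi|_{K_+}$ to almost all of $\R$. We call this extension $\Phi$ too. It satisfies \eqref{third} for every $s$ and almost every $x \in \R$.

The extension is locally essentially bounded. Indeed, given $k$, choose $M$ such that $\{|\Phi| > M\} \cap [-k,k + 3]$ has measure less than $1/3$. By Fubini's theorem, for almost every $x \in [-k,k]$ there is $s \in [0,1]$ for which \eqref{third} holds and $|\Phi| \leq M$ at $x + s$, $x + 2s$ and $x + 3s$. Then $|\Phi(x)| \leq 7M$.

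So $\Phi$ is a distribution, and \eqref{third} gives $\Phi''' = 0$. Thus $\Phi(x) = c_2x^2 + c_1x + c_0$ almost everywhere, and \eqref{graph} becomes the polynomial identity
\[
\Phi(\lambda_jx + t_j) = \lambda_j\Phi(x) + (\partial\lambda_j)x + \partial t_j, \qquad 1 \leq j \leq m.
\]
Comparing coefficients gives $c_2 = 0$, then $\partial\lambda_j = 0$, and then $\partial t_j = c_1t_j + (1 - \lambda_j)c_0$. From $t_1 = 0$ we get $c_0 = 0$, and from $t_2 = 1$ we get $c_1 = 0$. So $\partial$ vanishes on the generators of $\mathbb F$, which is the desired contradiction.
\end{proof}

\section{Proof of the main results}

\subsection{Combining the two factors}
Let $\varphi$ be a Schwartz function such that $\hat\varphi$ is supported in $\{1/2 \leq |\xi| \leq 2\}$, and $\sum_{j \in \Z}\hat\varphi(2^{-j}\xi) = 1$ for $\xi \neq 0$. Let $\vartheta$ be a Schwartz function with $\hat\vartheta = 1$ on $[-2,2]$. Write $\varphi_j(x) = 2^j\varphi(2^jx)$ and $\vartheta_j(x) = 2^j\vartheta(2^jx)$, so that $\varphi_j = \varphi_j \ast \vartheta_j$.

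Both $|\varphi_j|$ and $|\vartheta_j|$ are bounded by a multiple of $k_j(x) := 2^j(1 + 2^j|x|)^{-2}$, and $k_j \lesssim k_j \ast u_s$ for $s \geq j$. Hence, for every probability measure $\nu$ and $q \geq 1$,
\begin{equation}\label{kernel}
\|\nu \ast \varphi_j\|_q + \|\nu \ast \vartheta_j\|_q \lesssim \|\nu \ast u_s\|_q, \qquad s \geq j.
\end{equation}

\begin{proposition}\label{combine}
Suppose that we are in case \textup{(I)} or \textup{(II)}, that $e \in V$, and that \eqref{decay} holds. Then there is $\beta > 0$ such that
\begin{equation}\label{besov}
\|\pi_{e\sharp}\mu \ast \varphi_j\|_1 \lesssim 2^{-\beta j}, \qquad j \geq 1.
\end{equation}
Consequently, $\pi_{e\sharp}\mu$ has a density in $W^{\gamma,q}(\R)$ for some $\gamma > 0$ and $q > 1$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{dimProp} with $\epsilon = \delta/L$, and let $q'$ be the exponent conjugate to the resulting $q$. With $n = Lj$, formulas \eqref{selfsim} and \eqref{kernel} give
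\[
\E\|\eta_e^\omega \ast \vartheta_j\|_q \lesssim \E\|\eta_{e,n}^\omega \ast u_{S_n}\|_q \lesssim 2^{\delta j/q'}.
\]
Let $\Omega_j$ be the event in \eqref{decay}. For $\omega \notin \Omega_j$, convolution with $\pi_{e\sharp}\es \ast \varphi_j$ has norm $O(1)$ on $L^1$, and $O(2^{-\delta j})$ on $L^2$. By interpolation, its norm on $L^q$ is $O(2^{-2\delta j/q'})$. By \eqref{disint},
\[
\pi_{e\sharp}\mu \ast \varphi_j = \int(\pi_{e\sharp}\es \ast \varphi_j) \ast (\eta_e^\omega \ast \vartheta_j)\dd\tn(\omega).
\]
The integral over $\Omega_j$ has $L^1$ norm $O(2^{-\delta j})$, and the integral over its complement has $L^q$ norm $O(2^{-\delta j/q'})$. By H\"older's inequality, this proves \eqref{besov} on the unit neighbourhood of $\pi_e(K)$. Off that neighbourhood the $L^1$ norm is $O(2^{-j})$, by the decay of $\varphi$.

Finally, $\|\pi_{e\sharp}\mu \ast \varphi_j\|_\infty \lesssim 2^j$. Together with \eqref{besov}, this shows that $\|\pi_{e\sharp}\mu \ast \varphi_j\|_q$ decays exponentially for all $q$ close enough to $1$. Summing over $j$ gives the last claim.
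\end{proof}

\subsection{Concluding the proofs}
For part (b) of Theorem \ref{main}, we use Shmerkin's formula \cite[Theorem 6.6]{Sh2}. It states that if $\Psi$ has exponential separation and $q > 1$, then the $L^q$-dimension of $\mu$ is $\min\{1,\tau/(q - 1)\}$, where $\tau$ solves $\sum_jp_j^q|\lambda_j|^{-\tau} = 1$. In particular,
\begin{equation}\label{shmerkin}
\sum_jp_j^q|\lambda_j|^{1 - q} < 1 \quad\Longrightarrow\quad \|\mu \ast u_n\|_q = 2^{o(n)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Cover $\calP$ by countably many closed cubes $\calK \subset \calP$. Let $\calE$ be the union of the sets $E(N,\calK)$ from Proposition \ref{fourierProp}, over these cubes and all $N$, together with the algebraic points of $\calP$. Then $\Hd\calE = 0$. Fix $\Psi \notin \calE$ and $\bp$.

If $h < \chi$, then $\Hd\mu < 1$ by Lemma \ref{upperBound}, so $\mu$ is not absolutely continuous. If $h = \chi$, the claim is Proposition \ref{critical}. If $h > \chi$, take $N_0 = 2m$ and choose $N$ by Lemma \ref{choiceN}. We are in case (I), with $V \subset \{-1,1\}$ the orbit of $1$, and \eqref{decay} holds. So Proposition \ref{combine} gives absolute continuity and (a).

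For (b), suppose first that $\sum_jp_j^q|\lambda_j|^{1 - q} < 1$. The same inequality holds for some $q_1 > q$. By \eqref{shmerkin} and \eqref{kernel}, $\|\mu \ast \varphi_n\|_{q_1} \leq 2^{o(n)}$. Interpolating with \eqref{besov}, we see that $\|\mu \ast \varphi_n\|_q$ decays exponentially. So the density is in $L^q$.

Conversely, suppose that the density $f$ lies in $L^q$, and let $f_j$ be the density of $\psi_{j\sharp}\mu$. Since $f = \sum_jp_jf_j$,
\[
\|f\|_q^q \geq \sum_jp_j^q\|f_j\|_q^q = \|f\|_q^q\sum_jp_j^q|\lambda_j|^{1 - q}.
\]
Equality would make the sets $\psi_j(\{f > 0\})$ essentially disjoint subsets of $\{f > 0\}$. Then $\sum_j|\lambda_j| \leq 1$, and Jensen's inequality would give $h \leq H(\bp) \leq \chi$. As $h > \chi$, the inequality is strict, and $\sum_jp_j^q|\lambda_j|^{1 - q} < 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{planar}]
We may assume that $\Hd K > 1$. Take $N_0$ from Proposition \ref{fourierProp}, in setting (P). Let $E$ be the union of all the sets $E(N,S^1)$, together with the orbits of the non-generic vectors under the countable group generated by the orthogonal parts of the $\psi_j$. Then $\Hd E = 0$.

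Let $e \notin E$ and $\Hd\mu > 1$. By Lemma \ref{upperBound}, $h > \chi$. Choose $N$ by Lemma \ref{choiceN}. If the resulting group $G$ is finite, we are in case (I) with $V = Ge$. Otherwise we are in case (II). In both cases \eqref{decay} holds, and Proposition \ref{combine} completes the proof.
\end{proof}

\appendix

\section{Entropy lost under addition}\label{appendix}
We prove Lemma \ref{pairLemma}, the form of the inequality from \cite{OA,KK1} that was used above. The plan is to recover $k$ independent samples of $\nu$ from their sum, one scale at a time, and to bound the extra information needed.

\begin{proof}[Proof of Lemma \ref{pairLemma}]
\emph{Step 1: rounding.} Let $B$ have law $\nu$. Choose $J$ so that distinct values of $B$ are at least $2^{-J}$ apart, and put $B_j = B$ for $j \geq J$.

Suppose that $B_{j + 1}$ has been defined, with $2^{-j - 1}$-separated values. Go through these values in order of decreasing probability. Keep a value if it is at distance at least $2^{-j}$ from all values already kept. Otherwise send it to an already kept value at distance less than $2^{-j}$. This defines $B_j$ as a function of $B_{j + 1}$.

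The values of $B_j$ are $2^{-j}$-separated, and are among the values of $B_{j + 1}$. Also $|B - B_j| < 2^{1 - j}$. A kept value $x$ receives at most one other value from each side, so
\[
\tn(B_{j + 1} = x) \geq \tfrac13\tn(B_j = x).
\]

For each value $x$ of $B_{j + 1}$, let $U_x$ be the open interval of radius $2^{-j - 3}$ around $x$. These intervals are disjoint, and $\nu(U_x) \geq \tn(B_{j + 4} = x) \geq \tn(B_{j + 1} = x)/27$. Suppose that $y$ is sent to $x \neq y$. Then all distances between points of $U_x$ and $U_y$ lie in $[2^{-j - 2},2^{-j + 1}]$. The value $x$ is at least as likely as $y$, and is used at most twice. So, simultaneously for all such $y$, we can pair mass $\tn(B_{j + 1} = y)/54$ in $U_y$ with the same mass in $U_x$. This proves
\begin{equation}\label{changes}
\tn(B_{j + 1} \neq B_j) \leq 27P_j(\nu).
\end{equation}

\emph{Step 2: a sequence of guesses.} Take $j_0 < J$ such that $B_{j_0}$ is constant, and put $\hat B_{j_0} = B_{j_0}$. For $j \geq j_0$, put $\hat B_{j + 1} = \hat B_j$ if $|B - \hat B_j| < 2^{-j}$. Otherwise put $\hat B_{j + 1} = B_{j + 1}$, and say that $B$ \emph{jumps} at $j$.

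Then $\hat B_j$ is always a value of $B_j$, and $|B - \hat B_j| < 2^{1 - j}$. So $\hat B_j = B$ for $j > J$, and given $\hat B_j$ there are at most $16$ possibilities for $\hat B_{j + 1}$. Each jump replaces the guess by a different and later term of the sequence $(B_j)$. So the number of jumps is at most the number of $j$ with $B_{j + 1} \neq B_j$.

Fix an integer $b$ with $2^b \geq 2k$. Let $a_j$ be the probability that $B$ jumps at some level in $[j,j + b]$. If there is no such jump, then $|B - \hat B_j| < 2^{-j - b}$. By \eqref{changes},
\begin{equation}\label{jumps}
\sum_{j \geq j_0}a_j \leq 27(b + 1)\calW(\nu).
\end{equation}

\emph{Step 3: decoding.} Take independent copies $B^1,\ldots,B^k$ of $B$, with sum $\Sigma$, and let $\mathbf B_j = (\hat B_j^1,\ldots,\hat B_j^k)$. Then
\[
kH(\nu) - H(\nu^{\ast k}) = H(B^1,\ldots,B^k \mid \Sigma) \leq \sum_{j \geq j_0}H(\mathbf B_{j + 1} \mid \mathbf B_j,\Sigma).
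\]
Consider the event
\[
\mathcal A_j := \Big\{\Big|\Sigma - \sum_{i = 1}^k\hat B_j^i\Big| \geq 2^{-j - 1}\Big\},
\]
which is determined by $(\mathbf B_j,\Sigma)$. Let $\mathcal M_j$ be the event that some copy jumps at $j$, but $\mathcal A_j$ fails. Each of these two events forces some copy to jump in $[j,j + b]$, so $\tn(\mathcal A_j \cup \mathcal M_j) \leq ka_j$.

On $\mathcal M_j$, one copy has error at least $2^{-j}$, and more than half of this must be cancelled by the others. So a second copy also jumps in $[j,j + b]$. By independence, $\tn(\mathcal M_j) \leq k^2a_j^2$.

Off $\mathcal A_j \cup \mathcal M_j$ we have $\mathbf B_{j + 1} = \mathbf B_j$. The indicator of an event of probability $x$ has entropy at most $2\sqrt x$. Hence
\[
H(\mathbf B_{j + 1} \mid \mathbf B_j,\Sigma) \leq H(\mathbf 1_{\mathcal M_j}) + \tn(\mathcal A_j \cup \mathcal M_j) \cdot k\log 16 \leq (2k + 4k^2)a_j.
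\]
Summing over $j$ and using \eqref{jumps} proves the lemma.
\end{proof}

\end{document}
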